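\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[textwidth=16cm,textheight=22cm,centering]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{\bf Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Mat}{\mathrm{M}}
\newcommand{\Irr}{\mathrm{Irr}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\wt}{\mathrm{wt}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\ket}[1]{\lvert #1\rangle}
\newcommand{\hchi}{\widehat{\chi}}

\title{Quantum Fourier Transforms for Unit Groups of Finite Rings}
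\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $A$ be a finite ring. We construct a quantum circuit of size $\poly(\log|A|,\log(1/\varepsilon))$ which computes the Fourier transform over $A^{\times}$ with error $\varepsilon$ in operator norm. For $\GL_n(\Z/N\Z)$ the size is polynomial in $n$ and $\log N$, although the classification of the representations of these groups is a wild problem. The proof runs Clifford theory within a class of characters whose stabilizers are again unit groups, and it is valid in every residue characteristic. As an application we obtain efficient transforms for automorphism groups of finite abelian groups and for unitriangular groups over finite rings.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Results over General Finite Rings}

Let $G$ be a finite group whose elements are encoded by bit strings. Choose a complete list $(\pi_\lambda)$ of its irreducible unitary matrix representations. Label these representations, and their rows and columns, by bit strings too. The associated \emph{quantum Fourier transform} is the unitary map
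\begin{equation}\label{eq:QFT}
\ket{g}\longmapsto\sum_{\lambda,i,j}\sqrt{\frac{\dim\pi_\lambda}{|G|}}\;\pi_\lambda(g)_{ij}\,\ket{\lambda,i,j}.
\end{equation}
One asks whether some transform \eqref{eq:QFT} has a circuit of size polynomial in $\log|G|$. This is so for abelian groups \cite{Ki95}, for symmetric groups \cite{Be97}, and for several families built from them \cite{Ho97,MRR06}. We answer the question for the general linear groups over all finite rings.

Two results on general linear groups are available, both over a field. Moore--Rockmore--Russell \cite{MRR06} gave circuits of size $q^{O(n)}$ for $\GL_n(\F_q)$, and the lack of efficient ones is pointed out in the survey of Childs--van Dam \cite{CvD10}. Recently Bruinsma--Posta--Stokvis--Grinko--Ozols \cite{B+26} reached size polynomial in $\log q$ for $\GL_2(\F_q)$.

Over a ring such as $\Z/p^r\Z$ there is a further obstacle: one does not have the list $(\pi_\lambda)$. Nagornyj showed that the classification is wild, and the uniform constructions concern special classes, such as the regular representations \cite{SS17}. See Stasinski's survey \cite{St17}. Our main result shows that wildness does not prevent an efficient transform.

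Rings are associative with $1$ and need not be commutative. A finite ring is specified by a decomposition of its additive group into cyclic groups, together with the structure constants.

\begin{theorem}\label{thm:main}
For every finite ring $A$ there is a Fourier transform \eqref{eq:QFT} over $A^{\times}$ which, for every $0<\varepsilon<1/2$, is computed with error at most $\varepsilon$ in operator norm by a quantum circuit of size $\poly(\log|A|,\log(1/\varepsilon))$.
\end{theorem}

\begin{remark}
The polynomial is absolute, and the circuits are uniform in the following sense. A quantum polynomial-time preprocessing of $A$ produces, with high probability, a classical string described in \S\ref{sec:classical}. The string fixes the labels and the matrices in \eqref{eq:QFT}. From it, $A$ and $\varepsilon$, a deterministic polynomial-time algorithm writes down the circuit.
\end{remark}

The proof is an induction over the following objects. We write $J(A)$ for the Jacobson radical.

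\begin{definition}
A \emph{tracial triple} $\ft=(A,I,\theta)$ consists of a ring $A$ of prime power order, a two-sided ideal $I\subset J(A)$, and a character $\theta:1+I\to\C^{\times}$ such that
$$\theta(1+ax)=\theta(1+xa),\qquad\forall\ a\in A,\ x\in I.$$
We write $\Irr(\ft)$ for the set of classes of irreducible representations of $A^{\times}$ on which $1+I$ acts by $\theta$.
\end{definition}

\begin{theorem}\label{thm:step}
Let $\ft=(A,I,\theta)$ be a tracial triple, and let $I'\subset J(A)$ be such that $I'/I$ is a minimal non-zero ideal of $A/I$. One of the following holds.

\noindent (a) The character $\theta$ extends to $1+I'$. The stabilizer of any extension $\gamma$ is the unit group of a subring $A_\gamma$, and $(A_\gamma,I',\gamma)$ is a tracial triple. Induction is a bijection $\bigsqcup_\gamma\Irr(A_\gamma,I',\gamma)\to\Irr(\ft)$, where $\gamma$ runs over representatives of the $A^{\times}$-orbits.

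\noindent (b) There is a subring $B$ with $B+I'=A$ and $B\cap I'=I$. Tensoring with the Heisenberg--Weil representation attached to a finite unitary group gives a bijection $\Irr(B,I,\theta)\to\Irr(\ft)$.
\end{theorem}

\noindent The algebra behind this statement is developed in \S\ref{sec:tracial}. In \S\ref{sec:reduction} we prove it and turn both alternatives into circuits.

\begin{remark}
A general Clifford-theoretic circuit is given in \cite{B+26}. It assumes that the representations of a normal subgroup extend to their inertia groups, and it takes the orbit computations and the transforms over the little groups as subroutines. Our treatment of case (a) has the same shape. What has to be shown here is that the recursion stays within one class of objects, and that every step is computable. The orbit problems are wild, and we solve them with the canonical forms for matrix tuples of Qiao--Sun \cite{QS24}.
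\end{remark}

\begin{remark}
The use of subalgebras and of a commutator pairing goes back to the work of Halasi \cite{Ha04} and Boyarchenko \cite{Bo11} on groups $1+J$ with $J$ a nilpotent algebra. Alternating extensions of characters with Heisenberg steps is familiar from Bushnell--Kutzko \cite{BK93} and from \cite{SS17}. The identities in Proposition \ref{prop:der} are modelled on the relations between Dennis--Stein symbols \cite{DS73}.
\end{remark}

\subsection{Results over Finite Fields}

The induction ends with a product of general linear groups over fields, of uncontrolled ranks. We therefore need the following input, which goes beyond \cite{MRR06,B+26}. A full proof is included in \S\ref{sec:whittaker} and \S\ref{sec:field}.

\begin{theorem}\label{thm:field}
Theorem \ref{thm:main} holds for $A=\Mat_n(\F_q)$, uniformly in $n$ and $q$.
\end{theorem}

\begin{remark}
The proof passes between characters, matrix coefficients and Whittaker functions. It uses Gelfand's model of the cuspidal representations \cite{Gf70}, the Bernstein--Zelevinsky derivatives \cite{Ze81}, and Berg's deformation \cite{Br12} of the Schur transform of Bacon--Chuang--Harrow.
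\end{remark}

\subsection{Application to Matrix Groups}

\begin{corollary}\label{cor:ex}
The following groups have quantum Fourier transforms of size polynomial in $\log(1/\varepsilon)$ and in the indicated parameters.
\begin{itemize}
\item[(1)] $\GL_n(R)$ and its block triangular subgroups, for a finite ring $R$, with parameters $n$ and $\log|R|$. This includes $R=\Z/N\Z$ and the finite quotients of the valuation ring of a local field.
\item[(2)] The automorphism group of a finite abelian group $M$, with parameter $\log|M|$.
\item[(3)] The group $1+J$, for a finite nilpotent non-unital ring $J$, with parameter $\log|J|$. This includes the unitriangular groups over finite rings.
\end{itemize}
\end{corollary}

\noindent The proof is given in \S\ref{sec:general}. We do not treat $\mathrm{SL}_n$ or the other Lie types, and we do not optimize the degree of the polynomial.

\section{Preliminary}

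\subsection{Notation and Convention}

For a set $S$ of strings, $\C^S$ is the Hilbert space with orthonormal basis $S$. Inner products are linear in the first variable. For an irreducible representation $\pi$ of $G$ of dimension $d_\pi$, we define vectors of $\C^G$ by
$$f_{v,w}(g)=\sqrt{d_\pi/|G|}\;\langle\pi(g)v,w\rangle,\qquad f^{\pi}_{ij}(g)=\sqrt{d_\pi/|G|}\;\pi(g)_{ij},\qquad\hchi_\pi(g)=|G|^{-1/2}\,\tr\,\pi(g).$$
The transpose of \eqref{eq:QFT} is the \emph{synthesis map} $\ket{\lambda,i,j}\mapsto f^{\pi_\lambda}_{ij}$. A circuit can be transposed gate by gate, so it suffices to construct this map. On a finite field of characteristic $p$ we use the character $\psi(x)=\exp(2\pi i\,\mathrm{Tr}(x)/p)$, where $\mathrm{Tr}$ is the absolute trace.

\subsection{Efficient Operators}

Let $L$ be the logarithm of the order of the input ring. A contraction $T$, defined on a subspace of some $\C^S$, is \emph{efficient} if for every $\varepsilon$ one can write down, in time $\poly(L,\log(1/\varepsilon))$, a circuit $U$ with
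$$\|(1\otimes\langle0\rvert)\,U(v\otimes\ket0)-Tv\|\leq\varepsilon\|v\|.$$
A family $(T_t)$ is efficient if $\bigoplus_tT_t$ is, with $t$ held in a control register. A vector is efficient if it is so as a map from $\C$. A representation is efficient if the family of operators of the group elements is. If $T$ is an efficient isometry, then $U(v\otimes\ket0)$ is within $O(\sqrt\varepsilon)\|v\|$ of $Tv\otimes\ket0$, and so $T^{-1}$ is efficient on the image. We use the following standard rules.

\begin{itemize}
\item[(E1)] Products and tensor products of polynomially many efficient operators are efficient. So are complex conjugates, and averages over a set whose uniform superposition is efficient.
\item[(E2)] If a function $h$ is computable in quantum polynomial time with bounded error, then $\ket x\mapsto\ket{x,h(x)}$ is efficient. We say that $h(x)$ is \emph{recorded} by this map and \emph{erased} by its inverse. This covers discrete logarithms \cite{Sh97} and the factorization of polynomials over finite fields.
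\item[(E3)] Fourier transforms over products of cyclic groups are efficient \cite{Ki95}. Hence, in an efficient representation of such a group, the character of an eigenvector can be recorded or erased.
\item[(E4)] If $T$ is efficient on all of $\C^S$ and its non-zero singular values are at least $1/\poly(L)$, then the partial isometry in its polar decomposition is efficient. This is the singular value transformation by an odd approximation of the sign function \cite{GSLW19}, with phases computed as in \cite{Hh19}. In particular an efficient vector of norm at least $1/\poly(L)$ can be normalized.
\end{itemize}

We also use adjoints and (E4) for operators built from the group action on an efficient representation $H$. For this one treats the controlled action on $H$ as an exact gate, and replaces it by its circuit at the end. Rule (E4) will be nested only a bounded number of times.

\subsection{Some Classical Algorithms}\label{sec:classical}

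Besides linear algebra over $\Z/p^e\Z$, we use the following Las Vegas algorithms. They run in time polynomial in the dimensions and in $\log p$.

\begin{itemize}
\item[(C1)] For a finite $\F_p$-algebra one can find the radical, an isomorphism of the semisimple quotient with a product of matrix algebras over fields, and a minimal submodule of a given module \cite{Ro90}.
\item[(C2)] For a tuple of square matrices over $\F_p$ one can find a simultaneously conjugate tuple which depends only on the conjugacy class \cite{QS24}. For two conjugate tuples one can find a conjugating matrix \cite{BL08}.
\end{itemize}

The preprocessing factors $|A|$. For each $p$ dividing $|A|$ and each $p^e\leq|A|$, it finds a model of $\F_{p^e}$ with a generator of the multiplicative group, using \cite{Sh97}. It also draws one random string for (C1) and (C2). Their inputs will have length $\poly(L)$. By repetition and a union bound, a string of length $\poly(L)$ makes them succeed on all such inputs at once, with high probability. We fix it. \emph{From now on these algorithms are deterministic functions of their inputs.}

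\section{Tracial Characters and Related Computation}\label{sec:tracial}

Let $(A,I,\theta)$ be a tracial triple with $|A|$ a power of $p$. Put $J=J(A)$, so that $p\in J$. Replacing $(a,x)$ by $(g,xg^{-1})$ in the definition shows that $\theta$ is invariant under conjugation by $A^{\times}$.

\subsection{The Commutator Pairing}

Let $I'$ be as in Theorem \ref{thm:step}. The bimodule $X=I'/I$ is simple, so $JI'+I'J\subset I$. Thus $X$ is an $\F_p$-space, and $u\mapsto\bar u=u-1\bmod I$ identifies $(1+I')/(1+I)$ with $X$. Since $\theta$ is invariant,
$$\beta(\bar u,\bar u')=\theta(uu'u^{-1}u'^{-1})$$
is an alternating bicharacter of $X$. Call a bicharacter $\alpha$ of $X$ \emph{balanced} if
$$\alpha(xa,y)=\alpha(x,ay),\qquad\alpha(ax,y)=\alpha(x,ya),\qquad\forall\ a\in A.$$
A balanced bicharacter is invariant under conjugation by $A^{\times}$.

\begin{lemma}\label{lem:beta}
For $x,y\in I'$ we have $\beta(x,y)=\theta(1+xy)/\theta(1+yx)$. The bicharacter $\beta$ is balanced, and it is either trivial or non-degenerate.
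\end{lemma}
\begin{proof}
Put $g=1+(1+y)x$ and $u=1+yg$. Then $\bar g=x$ and $\bar u=y$ in $X$, and
$$u=(1+y)(1+yx),\qquad gug^{-1}=1+gy=(1+y)(1+xy).$$
This proves the formula. As $yx\in I$, we have $\theta(1+yxa)=\theta(1+ayx)$, whence $\beta(xa,y)=\beta(x,ay)$. The second identity follows by antisymmetry. The radical of $\beta$ is therefore a sub-bimodule of $X$.
\end{proof}

\begin{lemma}\label{lem:herm}
Suppose $\beta$ is non-degenerate. Then $A$ acts on both sides of $X$ through one simple quotient $\Mat_n(k)$. There is an identification $X=\Mat_n(k)$, with action $a\cdot x\cdot b=ax\phi(b)$ for an automorphism $\phi$ of $k$ of order $2$. Put $h(x,y)=\tr(\phi(x)y)$. For some $\kappa\in k$ with $\phi(\kappa)\neq\kappa$, the bicharacter $\alpha=\psi(\kappa h)$ is balanced and
\begin{equation}\label{eq:alpha}
\beta(x,y)=\alpha(x,y)/\alpha(y,x).
\end{equation}
\end{lemma}
\begin{proof}
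Let $e$ be the primitive central idempotent of $A/J$ which is the identity on the left of $X$. Since $\beta(e\cdot x,y)=\beta(x,y\cdot e)$, it is also the identity on the right. The simple bimodules over $\Mat_n(k)$ correspond to the factors of $k\otimes_{\F_p}k$. So $X$ has the stated form for some automorphism $\phi$.

Write $\beta(1,z)=\psi(\tr(Cz))$, with $C\neq0$. From $x=1\cdot\phi^{-1}(x)=x\cdot1$ we get
$$\beta(x,y)=\psi\big(\tr(C\phi^{-1}(x)y)\big)=\psi\big(\tr(Cy\phi(x))\big).$$
Hence $C\phi^{-1}(x)=\phi(x)C$ for all $x$. Scalar $x$ give $\phi^2=1$, and then $C$ is a scalar. If $\phi=1$, then $\beta(x,x)=1$ for $x=tE_{11}$ gives $\psi(Ct^2)=1$ for all $t\in k$. This is impossible, because the squares generate $k$ additively.

So $\phi$ has order $2$, the form $h$ is hermitian, and $\beta=\psi(Ch)$. Antisymmetry gives $C+\phi(C)=0$. By the additive Hilbert 90 we have $C=\kappa-\phi(\kappa)$, which yields \eqref{eq:alpha}. Finally $h(x\cdot a,y)=h(x,a\cdot y)$ and $h(a\cdot x,y)=h(x,y\cdot a)$, by the cyclicity of the trace.
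\end{proof}

\noindent If $\beta$ is trivial we put $\alpha=1$. In both cases $\alpha$ is balanced and satisfies \eqref{eq:alpha}.

\subsection{Stabilizers as Unit Groups}

Let $\Omega$ be the set of functions $\gamma:1+I'\to\C^{\times}$ with
$$\gamma|_{1+I}=\theta,\qquad\gamma(uu')=\gamma(u)\gamma(u')\alpha(\bar u,\bar u').$$
The group $A^{\times}$ acts on it by $(g\cdot\gamma)(u)=\gamma(g^{-1}ug)$. Let $M$ be the character group of $X$. We write it additively, and make it a bimodule by $(a\ell b)(x)=\ell(bxa)$.

\begin{lemma}\label{lem:torsor}
The set $\Omega$ is non-empty and is a torsor under $M$.
\end{lemma}
\begin{proof}
Give $(1+I')\times\mu_p$ the product $(u,z)(u',z')=(uu',zz'\alpha(\bar u,\bar u')^{-1})$. Through $(u,z)\mapsto\gamma(u)z$, the elements of $\Omega$ correspond to the characters of this group which extend the character $\theta(u)z$ of $(1+I)\times\mu_p$. The latter is trivial on all commutators by \eqref{eq:alpha}, so it extends. The quotient group is $X$.
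\end{proof}

\noindent The proof is effective. Let $u_1,\dots,u_s$ lift a basis of $X$. An extension amounts to a choice, for each $i$, of a $p$-th root of the value at $(u_i,1)^p$. To evaluate it at $u$, one writes $u=u_1^{e_1}\cdots u_s^{e_s}z$ with $z\in1+I$ and evaluates $\theta(z)$. We compute one $\gamma_0\in\Omega$, and encode $\gamma\in\Omega$ by $\gamma/\gamma_0\in M$.

\begin{proposition}\label{prop:der}
For $\gamma\in\Omega$, the formula
$$D_\gamma(a)(x)=\gamma(1+ax)/\gamma(1+xa),\qquad a\in A,\ x\in I',$$
defines a derivation $D_\gamma:A\to M$. For $b\in I'$ and $g\in A^{\times}$ we have
\begin{equation}\label{eq:action}
D_\gamma(b)=\beta(b,\cdot),\qquad(g\cdot\gamma)/\gamma=-D_\gamma(g)g^{-1}.
\end{equation}
Consequently $A_\gamma=\ker D_\gamma$ is a subring, and $A_\gamma^{\times}$ is the stabilizer of $\gamma$.
\end{proposition}
\begin{proof}
Write $\{a,x\}$ for the quotient. It equals $1$ for $x\in I$. It equals $\beta(a,x)$ for $a\in I'$, by Lemma \ref{lem:beta}.

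With $z=x+(1+xa)y$ we have $(1+ax)(1+ay)=1+az$ and $(1+xa)(1+ya)=1+za$. Moreover $\alpha(ax,ay)=\alpha(x,aya)=\alpha(xa,ya)$. Hence
$$\{a,x+(1+xa)y\}=\{a,x\}\{a,y\}.$$
Letting $y$ run over $I$ shows that $\{a,x\}$ depends only on $x\bmod I$. Since $xay\in I$, it follows that $\{a,\cdot\}\in M$.

With $c=a+(1+ax)b$ we have $(1+ax)(1+bx)=1+cx$ and $(1+xa)(1+xb)=1+xc$. Moreover $\alpha(ax,bx)=\alpha(axb,x)$ and $\alpha(xa,xb)=\alpha(x,axb)$. Hence
\begin{equation}\label{eq:add}
\{a+b+axb,x\}=\{a,x\}\{b,x\}\beta(axb,x).
\end{equation}
First let $b$ run over $I'$. Then $axb\in I$, and $b'=(1+ax)b$ also runs over $I'$. We obtain $\{a+b',x\}=\{a,x\}\beta(b',x)$ for all $a\in A$ and $b'\in I'$. For general $b$, the left side of \eqref{eq:add} is thus $\{a+b,x\}\beta(axb,x)$. So $D_\gamma$ is additive.

Inserting $\gamma(1+bxa)$ gives $\{ab,x\}=\{a,bx\}\{b,xa\}$, which is the Leibniz rule. Lastly $\gamma(1+g^{-1}xg)/\gamma(1+x)=\{g,g^{-1}x\}^{-1}$, which is the second formula of \eqref{eq:action}. A unit of $A$ lying in $A_\gamma$ has finite order, so it is a unit of $A_\gamma$.
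\end{proof}

\subsection{Canonical Representatives}

\begin{proposition}\label{prop:canon}
There is a polynomial-time function $\Omega\to A^{\times}$, $\delta\mapsto r_\delta$, such that $r_\delta^{-1}\cdot\delta$ depends only on the orbit of $\delta$.
\end{proposition}
\begin{proof}
Put $D=D_{\gamma_0}$ and $\bar A=A/pA$. By \eqref{eq:action} the action on the coordinate $\ell=\delta/\gamma_0$ is
$$g*\ell=g\ell g^{-1}-D(g)g^{-1},$$
and it factors through $\bar A^{\times}$. Let $W=\bar A\oplus M$ be the ring in which $M$ is an ideal of square zero. Let $\mathbf x$ be the tuple in $\End_{\F_p}(W)$ formed by the right multiplications by a basis of $W$, and by the projection onto $\bar A$. Its commutant consists of the left multiplications $L_a$ with $a\in\bar A$.

Define $\partial_\ell(a,m)=(0,D(a)+\ell a)$. The Leibniz rule gives $L_g\partial_\ell L_g^{-1}=\partial_{g*\ell}$, and $\partial_\ell(1)$ determines $\ell$. By (C2), conjugate $(\mathbf x,\partial_\ell)$ to its canonical form $(\mathbf x',\partial')$. Then conjugate $\mathbf x'$ back to $\mathbf x$, by a matrix computed from $\mathbf x'$ and $\mathbf x$ alone. The result depends only on the orbit of $\ell$. The total conjugation fixes $\mathbf x$, so it is given by some $L_g$, and the result is $(\mathbf x,\partial_{g*\ell})$. Take for $r_\delta$ a lift of $g^{-1}$ to $A$.
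\end{proof}

\subsection{Extension from the Radical}

\begin{proposition}\label{prop:ext}
If $I=J$, then $\theta$ extends to a character $\widetilde\theta$ of $A^{\times}$ which can be evaluated in polynomial time.
\end{proposition}
\begin{proof}
By Swan's theorem, $K_1(A,J)$ is the quotient of $1+J$ by the subgroup generated by the elements $(1+ax)(1+xa)^{-1}$ with $a\in A$, $x\in J$; see \cite[Theorem 2.1]{Sw71} or \cite[Theorem 1.15]{Ol88}. So $\theta$ is a character of $K_1(A,J)$. Consider the exact sequence \cite{Mi71}
$$K_2(A/J)\to K_1(A,J)\to K_1(A)\to K_1(A/J).$$
Its first term vanishes, because $K_2$ of a finite field does. Its last term has order prime to $p$. Hence $\theta$ extends to a character of $K_1(A)$ of $p$-power order. Let $\widetilde\theta$ be its pull-back to $A^{\times}$.

This character is trivial on elements of order prime to $p$. It is also trivial on $1+ea(1-e)$ for every idempotent $e$, since units $1+xy$ and $1+yx$ have the same class in $K_1$. Given $g$, write its image in $(A/J)^{\times}=\prod\GL_{n_i}(k_i)$ as a product of elementary matrices and one diagonal element. Lift each elementary matrix to some $1+ea(1-e)$, lifting the idempotent by the iteration $e\mapsto3e^2-2e^3$. Lift the diagonal element arbitrarily, and raise it to an exponent which is $0$ modulo $|J|$ and $1$ modulo $\prod(|k_i|-1)$. The product $g'$ of these lifts satisfies $\widetilde\theta(g')=1$ and $g'^{-1}g\in1+J$. Thus $\widetilde\theta(g)=\theta(g'^{-1}g)$.
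\end{proof}

\section{Fourier Transform: Reduction to Finite Fields}\label{sec:reduction}

We keep the notation of \S\ref{sec:tracial} and put $G=A^{\times}$. The first two subsections prove Theorem \ref{thm:step}. They also show how to pass efficiently from matrix coefficients of the smaller triples to those of $\ft$.

\subsection{Abelian Case}

Suppose $\beta$ is trivial. Then $\Omega$ is the set of characters extending $\theta$. By Proposition \ref{prop:der} we have $I'\subset A_\gamma$. This ideal is nilpotent, and $(A_\gamma,I',\gamma)$ is tracial by the definition of $A_\gamma$. Clifford's theorem now gives alternative (a).

Take for $\gamma$ the representatives of Proposition \ref{prop:canon}, so that $r_\delta\cdot\gamma=\delta$ for $\delta\in G\cdot\gamma$. Let $\sigma\in\Irr(A_\gamma,I',\gamma)$ have basis $(b_i)$. We give the induced representation $\pi$ the basis $r_\delta\otimes b_i$, labelled by $(\delta,i)$. The label of $\pi$ is $\gamma$ followed by the label of $\sigma$.

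\begin{lemma}\label{lem:stepa}
There is an efficient isometry, independent of $\sigma$, which sends $\ket{\gamma,\delta,\delta'}\otimes f^\sigma_{ij}$ to $f^\pi_{(\delta,i),(\delta',j)}$.
\end{lemma}
\begin{proof}
As $d_\pi/|G|=d_\sigma/|A_\gamma^{\times}|$, we have
$$f^\pi_{(\delta,i),(\delta',j)}=\sum_{b\in A_\gamma^{\times}}f^\sigma_{ij}(b)\,\ket{r_\delta\,b\,r_{\delta'}^{-1}}.$$
Perform this translation, and erase $\gamma=r_\delta^{-1}\cdot\delta$. The resulting function $f$ satisfies $f(ugu')=\delta(u)f(g)\delta'(u')$ for $u,u'\in1+I'$. So $\delta$ and $\delta'$ are determined by the eigenvalues of the left and right translations by $u_1,\dots,u_s$. We erase them by (E3).
\end{proof}

\subsection{Heisenberg Case}

Suppose $\beta$ is non-degenerate. Put $\gamma=\gamma_0$ and $B=A_\gamma$. By \eqref{eq:action}, $D_\gamma$ induces an isomorphism $I'/I\to M$. Hence $B+I'=A$ and $B\cap I'=I$, and so
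$$G=(1+I')B^{\times},\qquad(1+I')\cap B^{\times}=1+I.$$
The data of Lemma \ref{lem:herm} are found by (C1) and linear algebra. Write $|k|=q^2$ and $N=\dim_kX$. Conjugation by $G$ on $X$ is $k$-linear and preserves $h$.

Let $\tau$ be the irreducible unitary projective representation of $X$ with $\tau(x)\tau(y)=\alpha(x,y)\tau(x+y)$. It has dimension $q^N$. To realize it, choose a symplectic $\F_p$-basis of $X$ for $\beta$. After rescaling by roots of unity, the basis vectors act as the standard shift and phase operators on a tensor power of $\C^p$. Each $\tau(x)$ is then a computable root of unity times a product of these operators. Consequently the unitary map
\begin{equation}\label{eq:heis}
\ket{v,w}\mapsto q^{-N/2}\sum_{x\in X}\tau(x)_{vw}\ket x
\end{equation}
is efficient: it consists of a subtraction, an abelian Fourier transform and a phase.

We use G\'erardin's theorem \cite[Theorem 3.3, Corollary 4.9.2]{Ge77}, which holds in every characteristic. It provides a representation $\omega$ of the unitary group of $(X,h)$ on the space of $\tau$ with
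$$\omega(g)\tau(x)\omega(g)^{-1}=\tau(gx),\qquad\tr\,\omega(g)=(-1)^rq^{N-r},\quad r=\mathrm{rank}_k(g-1).$$

The map $u\mapsto\gamma(u)\tau(\bar u)$ is the unique irreducible representation of $1+I'$ lying over $\theta$. Since $B^{\times}$ fixes $\gamma$, the formula
$$\pi(ub)=\gamma(u)\tau(\bar u)\omega(b)\otimes\sigma(b),\qquad u\in1+I',\ b\in B^{\times},$$
defines a representation of $G$ for each representation $\sigma$ of $B^{\times}$ lying over $\theta$. Conversely, a representation of $G$ over $\theta$ is isotypic for $1+I'$. Dividing the action of $b$ by $\omega(b)$ recovers $\sigma$ on the multiplicity space. This proves alternative (b), and with it Theorem \ref{thm:step}. We give $\pi$ the label of $\sigma$ and the tensor product basis.

\begin{lemma}\label{lem:stepb}
There is an efficient isometry, independent of $\sigma$, which sends $\ket{v,w}\otimes f^\sigma_{ij}$ to $f^\pi_{(v,i),(w,j)}$.
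\end{lemma}
\begin{proof}
Choose a computable section $x\mapsto u_x$ of $1+I'\to X$. The bijection $(x,b)\mapsto u_xb$ from $X\times B^{\times}$ to $G$ is computable in both directions, and
$$f^\pi_{(v,i),(w,j)}(u_xb)=\gamma(u_x)\cdot q^{-N/2}\big(\tau(x)\omega(b)\big)_{vw}\cdot f^\sigma_{ij}(b).$$
By \eqref{eq:heis} it suffices to implement, uniformly for $g$ in the unitary group, the unitary operator $K_g$ on $\C^X$ which sends each function $\tau(x)_{vw}$ to $(\tau(x)\omega(g))_{vw}$.

By Schur's lemma,
$$\sum_{x}\tau(gx)\tau(x)^{-1}=\omega(g)\sum_x\tau(x)\omega(g)^{-1}\tau(x)^{-1}=(-1)^rq^{2N-r}\omega(g).$$
The summand on the left is $\alpha(y,x)^{-1}\tau(y)$ with $y=gx-x$. It depends only on $y$, because $Y=(g-1)X$ is orthogonal to $\ker(g-1)$. With a linear section $s:Y\to X$ of $g-1$, we get $\omega(g)=(-q)^{-r}\sum_{y\in Y}\alpha(y,sy)^{-1}\tau(y)$. Therefore
$$(K_gf)(x)=(-q)^{-r}\sum_{y\in Y}\alpha(y,sy)^{-1}\alpha(x,y)f(x+y).$$
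This operator acts separately on each coset $x_0+Y$. Put $x=x_0+y_1$ and $x+y=x_0+y_2$, and expand the bicharacters. The kernel becomes
$$|Y|^{-1/2}\,z_1(x_0,y_1)\,\zeta(y_1,y_2)\,z_2(x_0,y_2),$$
with computable phases $z_1,z_2$ and a computable bicharacter $\zeta$ of $Y$. As $K_g$ is unitary, $\zeta$ is non-degenerate. So $K_g$ is a product of two diagonal operators, a linear substitution and the Fourier transform on $Y$.
\end{proof}

\subsection{General Case}\label{sec:general}

\begin{proof}[Proof of Theorem \ref{thm:main}, assuming Theorem \ref{thm:field}]
The ring is the product of its primary components, and the transform of a product is the tensor product of the transforms. So let $|A|$ be a power of $p$.

Start from the triple $(A,0,1)$. As long as the ideal of the current triple is not the radical, choose $I'$ by (C1), inside the part of $J/I$ annihilated by $J$ on both sides. Then pass to a triple given by Theorem \ref{thm:step}. The order of the quotient of the ring by the ideal drops by a factor of at least $p$. We reach a triple with $I=J$ after at most $\log_p|A|$ steps.

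All these triples have descriptions of polynomial size. The rings and ideals are additive subgroups of the input ring. The character is described by the elements $u_i$ and the values $\gamma(u_i)$ from the abelian steps so far. It is evaluated by descending the chain of ideals once, as explained after Lemma \ref{lem:torsor}. Hence every construction of \S\ref{sec:tracial} takes polynomial time at every step.

Consider a last triple $(A_*,J_*,\theta_*)$. By Proposition \ref{prop:ext} its irreducible representations are the $\pi=\widetilde\theta_*\otimes\sigma$, with $\sigma$ irreducible for $(A_*/J_*)^{\times}=\prod\GL_{n_i}(k_i)$. We have
$$f^\pi_{ij}(g)=|J_*|^{-1/2}\,\widetilde\theta_*(g)f^\sigma_{ij}(g\bmod J_*).$$
This vector is obtained from Theorem \ref{thm:field}, a uniform superposition over $J_*$ and a phase. Only polynomially many pairs $(n_i,|k_i|)$ can occur, and $k_i$ is identified with our fixed model by finding a root of a polynomial. So this synthesis map is efficient, uniformly in the triple.

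By Theorem \ref{thm:step}, each irreducible representation of $A^{\times}$ has now received exactly one label. It consists of the canonical $\gamma$ at each abelian step, followed by the label of $\sigma$. A row index consists of an element $\delta$ for each abelian step, an index $v$ for each Heisenberg step, and a row index of $\sigma$.

On the input $\ket{\lambda,i,j}$, the circuit first records the chain of triples, which is a function of $\lambda$. It applies the synthesis map of the last triple. It then returns along the chain. At each step it erases the later triple, which is a function of the earlier one and of $\gamma$, and applies Lemma \ref{lem:stepa} or Lemma \ref{lem:stepb}. The output is $f^{\pi_\lambda}_{ij}$. This is a product of polynomially many efficient isometries.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:ex}]
For (1) take $\Mat_n(R)$ or a block triangular subring, and for (2) take $\End(M)$. For (3) let $m$ be the additive exponent of $J$, and take $A=\Z/m\Z\oplus J$. Then $A^{\times}=(\Z/m\Z)^{\times}\times(1+J)$. Apply the transform of $A^{\times}$ with the first factor in uniform superposition.
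\end{proof}

\section{Whittaker Vectors and Characters}\label{sec:whittaker}

From now on $k=\F_q$, $k_d=\F_{q^d}$, $G_m=\GL_m(k)$ and $G=G_n$.

\subsection{Representations and Their Derivatives}

The cuspidal representations $\rho$ of $G_d$ correspond to the Frobenius orbits of length $d$ of characters of $k_d^{\times}$. We label $\rho$ by $d=d_\rho$ and by the least exponent in its orbit, and we put $q_\rho=q^{d}$. There are at most $q^d/d$ of them. We recall three facts from \cite{Gr55}, \cite[\S\S 9, 13]{Ze81}, \cite[Chapter IV]{Ma95} and \cite{DL76}.

\begin{itemize}
\item[(F1)] The irreducible representations $\pi_\lambda$ of $G_n$ are labelled by the families of partitions $\lambda=(\lambda_\rho)$ with $\sum d_\rho|\lambda_\rho|=n$. The map $\pi_\lambda\mapsto\bigotimes s_{\lambda_\rho}$ to products of Schur functions takes parabolic induction to the product, and Jacquet modules to the coproduct. If each $\lambda_\rho$ has at most one row, then $\pi_\lambda$ has exactly one line of Whittaker vectors and is called \emph{generic}. Otherwise it has none. The \emph{support} of $\pi_\lambda$ is the multiset containing $|\lambda_\rho|$ copies of $\rho$.
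\item[(F2)] With $h(x)$ denoting hook lengths, we have
$$\dim\pi_\lambda=H(\lambda)\prod_{i=1}^n(q^i-1),\qquad H(\lambda)=\prod_\rho\Big(q_\rho^{\sum_j\binom{\lambda_{\rho,j}}2}\prod_{x\in\lambda_\rho}(q_\rho^{h(x)}-1)^{-1}\Big).$$
\item[(F3)] For a partition $\nu$ of $n$, let $T_\nu=\prod k_{\nu_i}^{\times}$ be the corresponding torus and $z_\nu$ the order of its Weyl group. For irreducible $\pi$ put $F_\nu=\sum_\vartheta\langle\tr\,\pi,R_{T_\nu}^{\vartheta}\rangle\,\vartheta$, where $R_{T_\nu}^\vartheta$ are the Deligne--Lusztig characters. Then $F_\nu(t)=\tr\,\pi(t)$ for regular $t$, and
$$\Phi_\pi=\sum_{\nu}\sum_{t\in T_\nu}(z_\nu|T_\nu|)^{-1/2}F_\nu(t)\ket{\nu,t}$$
is a unit vector. Suppose $\vartheta=(\vartheta_i)$ occurs in $F_\nu$. Each $\vartheta_i$ is the pull-back, under the norm, of a character belonging to a unique cuspidal $\rho_i$. The support of $\pi$ consists of $\nu_i/d_{\rho_i}$ copies of $\rho_i$ for each $i$.
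\end{itemize}

Let $U\subset G$ be the upper unitriangular group. For a composition $c$ of $n$, put $\psi_c(u)=\psi(\sum u_{i,i+1})$, where the sum is over those $i$ such that $i$ and $i+1$ lie in the same part of $c$. Let $e_c$ be the idempotent projecting onto the $(U,\psi_c)$-eigenvectors. For $0\leq m<n$, consider the subgroup of $U$ whose upper left $m\times m$ block is trivial, with the character $\psi(\sum_{i>m}u_{i,i+1})$. Its idempotent $e^{(m)}$ commutes with $G_m$. Put $Y_m=\prod_{j=m+1}^{n-1}(k^j\setminus\{0\})$.

\begin{lemma}\label{lem:BZ}
There are computable elements $g_y\in G$, equal to $1$ for a distinguished $y^\circ\in Y_m$, such that for every representation $\mathcal H$ of $G$ the map
$$\bigoplus_{m<n}\C^{Y_m}\otimes e^{(m)}\mathcal H\to\mathcal H,\qquad\ket{m,y}\otimes v\mapsto g_yv,$$
is unitary. It is efficient if $\mathcal H$ is. By iteration, the same holds for a map
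\begin{equation}\label{eq:BZ}
\bigoplus_c\C^{Y_c}\otimes e_c\mathcal H\to\mathcal H,
\end{equation}
where $c$ runs over the compositions with positive parts and $Y_c$ is a product of sets of the above kind.
\end{lemma}
\begin{proof}
We describe the inverse. Record the character $y_{n-1}\in k^{n-1}$ by which the last column of $U$ acts. If it is trivial, stop with $m=n-1$. Otherwise apply an element of $G_{n-1}$, computed from $y_{n-1}$, which moves the character to $\psi(u_{n-1,n})$; take the identity if no move is needed. This eigenspace is stable under the preceding column and under $G_{n-2}$. Repeat with that column. Each stage is efficient by (E3).
\end{proof}

For $\pi=\pi_\lambda$ on the space $V$, let $\wt_m(\pi)=|Y_m|\dim(e^{(m)}V)/d_\pi$ be the relative dimension of the $m$-th summand. By (F1) and Pieri's rule, $e^{(m)}V$ is the sum of the representations $\pi_{\lambda'}$ of $G_m$ such that every $\lambda_\rho/\lambda'_\rho$ is a horizontal strip. Thus
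\begin{equation}\label{eq:wt}
\wt_m(\pi)=\frac1{q^n-1}\sum_{\lambda'}\frac{H(\lambda')}{H(\lambda)}.
\end{equation}
Let $m(\pi)$ be the least $m$ with $e^{(m)}V\neq0$. For this $m$ the only term is $\lambda^-$, obtained by deleting all first rows. Put $\mu_j=\sum_\rho d_\rho\lambda_{\rho,j}$, and let $\mu=(\mu_t,\dots,\mu_1)$ list the non-zero $\mu_j$. By iteration $e_\mu V$ is a line. We write $\xi=\xi_\pi$ for a unit vector in it.

\begin{lemma}\label{lem:large}
We have $\wt_{m(\pi)}(\pi)\geq1/(44n)$. If $\pi$ is generic and its support contains a cuspidal representation of $G_d$ with $d<n$, then $\wt_d(\pi)\geq q^{-d}/(44n)$.
\end{lemma}
\begin{proof}
The hook lengths in the first row of $\lambda_\rho$ are distinct, and their sum is $\binom{\lambda_{\rho,1}}2+|\lambda_\rho|$. So (F2) gives
$$q^{-n}\frac{H(\lambda^-)}{H(\lambda)}=\prod_\rho\prod_{x\text{ in the first row}}(1-q_\rho^{-h(x)})\geq\prod_{d\leq n}\prod_{h\geq1}(1-q^{-dh})^{q^d/d}.$$
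For $0<x\leq1/2$ we have $-\sum_h\log(1-x^h)\leq x+4x^2$. The last product is therefore at least
\begin{equation}\label{eq:mertens}
\exp\Big(-\sum_{d\leq n}\frac{1+4q^{-d}}d\Big)\geq\frac1{16en}>\frac1{44n}.
\end{equation}
The first bound follows from \eqref{eq:wt}. For generic $\pi$ we have $H(\lambda^-)=1$. The second bound follows by keeping in \eqref{eq:wt} the term of the cuspidal representation, for which $H(\lambda')=1/(q^d-1)$.
\end{proof}

\subsection{Copying of Characters}

Give $\End(V)$ the Hilbert--Schmidt norm and the action $(g,h)Z=\pi(g)Z\pi(h)^{-1}$. The uniform superposition over $G$ is efficient by (E4), since $G$ has density more than $1/4$ in $\Mat_n(k)$.

\begin{proposition}\label{prop:Delta}
Let $\mathcal H$ be an efficient representation of $G\times G$. There is an efficient isometry $\Delta$, defined on the vectors fixed by the diagonal subgroup, such that
$$\Delta\big(\iota(d_\pi^{-1/2}\mathrm{Id})\big)=\iota(\pi(e_\mu))$$
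for every irreducible $(\pi,V)$ and every equivariant isometry $\iota:\End(V)\to\mathcal H$.
\end{proposition}
\begin{proof}
Define an efficient operator $C_m$ as follows. Average over the diagonal subgroup. Apply the inverse map of Lemma \ref{lem:BZ} for the first factor. Act by $(1,g_y^{-1})$. Finally pair the register $\ket{m,y}$ with the uniform superposition over $Y_m$. On $\End(V)$ this sends $\mathrm{Id}$ to $|Y_m|^{1/2}\pi(e^{(m)})$. So $C_m^*C_m$ acts by $\wt_m(\pi)$ on the diagonal invariants of type $\pi$, and by zero on the orthogonal complement of all the invariants.

By Lemma \ref{lem:large}, the non-zero eigenvalues of $n^{-1}\sum_{l\leq m}C_l^*C_l$ are at least $1/(44n^2)$. By (E4), the projection $P_m$ onto the invariants with $m(\pi)\leq m$ is efficient. Put $P_{-1}=0$, and apply (E4) and Lemma \ref{lem:large} again to
$$\frac1{2n}\sum_m\ket m\otimes C_m(P_m-P_{m-1}).$$
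We obtain an efficient map which sends the normalized identity of $V$ to $\ket{m(\pi)}$ tensored with the normalized identity of $V^-=e^{(m(\pi))}V$.

Now $V^-$ is irreducible for $G_{m(\pi)}$, and $\End(V^-)\subset\End(V)$. We repeat the construction for this smaller group, controlled by the recorded integer. After at most $n$ consecutive rounds we have $\ket\mu\otimes\iota(\pi(e_\mu))$. The second factor lies in $e_\mu\mathcal H$ for the first copy of $G$. So $\mu$ can be read from it by \eqref{eq:BZ}, and erased.
\end{proof}

\begin{corollary}\label{cor:copy}
Let $\mathcal H$ be an efficient representation of $G$. There are efficient isometries on $\mathcal H$ which, on every irreducible subrepresentation $(\pi,V)$, are given by
$$\Theta:v\mapsto f_{v,\xi}\otimes\xi\qquad\text{and}\qquad v\mapsto v\otimes\hchi_\pi.$$
The isometry $\hchi_\pi\mapsto f_{\xi,\xi}$ is also efficient.
\end{corollary}
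\begin{proof}
Let $v$ be a unit vector and $(b_i)$ an orthonormal basis of $V$. We can form
$$|G|^{-1/2}\sum_g\ket g\otimes gv=d_\pi^{-1/2}\sum_if_{v,b_i}\otimes b_i.$$
Let one copy of $G$ act on $\mathcal H$, and the other on $\C^G$ by left translation. Then $\langle\cdot,b\rangle a\mapsto f_{v,b}\otimes a$ is an equivariant isometry from $\End(V)$. So $\Delta$ produces $f_{v,\xi}\otimes\xi$.

For the two-sided action on $\C^G$, the isometry $\langle\cdot,b\rangle a\mapsto f_{a,b}$ shows that $\Delta\hchi_\pi=f_{\xi,\xi}$. For the remaining map, apply $\Theta$ twice, then $\Theta^{-1}$, then $\Delta^{-1}$:
$$v\mapsto f_{v,\xi}\otimes f_{\xi,\xi}\otimes\xi\mapsto v\otimes f_{\xi,\xi}\mapsto v\otimes\hchi_\pi.\qedhere$$
\end{proof}

\subsection{Computation of Labels}

Put $Q=(10n)^5$. Call an integer $d$, or a cuspidal representation of $G_d$, \emph{small} if $q^d\leq Q$.

\begin{lemma}\label{lem:class}
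Let $m\leq n$. Consider the conjugacy classes of $G_m$ with square-free characteristic polynomial, or all classes if $m$ is small. The map from the Frobenius normal form of a class to the uniform superposition over the class is efficient. For small cuspidal $\rho$ the vector $\hchi_\rho$ is efficient.
\end{lemma}
\begin{proof}
Let $x$ be the normal form. Its centralizer $Z$ is the unit group of a computable subalgebra of $\Mat_m(k)$. In the first case the density of $Z$ in this algebra is $\prod(1-q^{-\deg f})$, over distinct monic irreducible polynomials $f$. This is at least $1/(44n)$, as in \eqref{eq:mertens}. In the second case the density is at least $2^{-m}\geq1/Q$. So the uniform superposition over $Z$ is efficient by (E4).

Let $h_y$ be a computable element with $h_yxh_y^{-1}=y$. Apply the bijection $g\mapsto(y,h_y^{-1}g)$, where $y=gxg^{-1}$, to the uniform superposition over $G_m$. Then remove the superposition over $Z$, and erase $x$.

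For small $d$, the group $G_d$ has at most $q^d\leq Q$ classes. They can be listed in polynomial time. Their sizes and the values of the cuspidal characters are given by Green's explicit formulas \cite{Gr55}. This gives the last assertion.
\end{proof}

Let $\hchi_\pi^{\,\mathrm{reg}}$ and $\Phi_\pi^{\mathrm{reg}}$ denote the truncations to regular semisimple elements. A square-free characteristic polynomial of factorization type $\nu$ belongs to exactly $z_\nu$ elements of $T_\nu$, and its class has relative size $1/|T_\nu|$. Use Lemma \ref{lem:class} to replace the superposition over the class by the polynomial. Then replace the polynomial by the uniform superposition over these $z_\nu$ elements. By (F3) this is an efficient isometry $\Psi$ with
\begin{equation}\label{eq:Psi}
\Psi(\hchi_\pi^{\,\mathrm{reg}})=\Phi_\pi^{\mathrm{reg}}.
\end{equation}

\begin{lemma}\label{lem:reg}
Let $\pi$ be irreducible for $G_m$, with $m\leq n$. If its support has no small member, then $\|\Phi_\pi^{\mathrm{reg}}\|^2\geq49/50$.
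\end{lemma}
\begin{proof}
Let $F_\nu\neq0$. By (F3) all $q^{\nu_i}$ exceed $Q$, and each $\vartheta_i$ ranges over at most $n$ characters. If a function on a finite abelian group involves at most $K$ characters, then its squared modulus is at most $K$ times its mean, by Cauchy--Schwarz. We apply this in one or two of the variables $t_i$, the others being fixed.

If $t$ is not regular, then some $t_i$ lies in a proper subfield containing $k$, or two entries $t_i,t_j$ with $\nu_i=\nu_j$ are conjugate. These conditions have density at most $4Q^{-1/2}$ and $n/Q$ respectively. So the non-regular elements carry a proportion at most $4n^2Q^{-1/2}+n^5/Q<1/50$ of $\sum_t|F_\nu(t)|^2$.
\end{proof}

\begin{proposition}\label{prop:label}
In an efficient representation of $G$, the label $\lambda$ of a $\pi_\lambda$-isotypic vector can be recorded efficiently.
\end{proposition}
\begin{proof}
By Corollary \ref{cor:copy} it suffices to find $\lambda$ from $\hchi_\pi$, by an algorithm with measurements and with exponentially small error. One then defers the measurements, copies the answer and reverses the computation. The same corollary supplies as many copies of a character as we need.

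\emph{Step 1: reduction to generic representations.} Turn $\hchi_\pi$ into $f_{\xi,\xi}$, and read $\mu$ by \eqref{eq:BZ}. By (F1) the Jacquet module of type $\mu$ has just one generic constituent. It is $\sigma_t\otimes\dots\otimes\sigma_1$, where the support of $\sigma_j$ contains $\lambda_{\rho,j}$ copies of $\rho$, and it contains $\xi$. So $f_{\xi,\xi}$ is $\sigma_j$-isotypic under right translation by the block $G_{\mu_j}$. Corollary \ref{cor:copy} for these blocks yields all the $\hchi_{\sigma_j}$. It remains to find the support of a generic representation $\sigma$ of $G_m$.

\emph{Step 2: splitting.} Apply Lemma \ref{lem:BZ}, for right translation, to a copy of $\hchi_\sigma$, and measure the index $l$ of the summand. The outcome $l$ has probability $\wt_l(\sigma)$. If $l>0$, the remaining vector lies in the Jacquet module of type $(l,m-l)$. By (F1) its constituents are products $\sigma'\otimes\sigma''$ of generic representations whose supports add up to that of $\sigma$. Copy the characters of both blocks and discard the vector. Distinct isotypic components are orthogonal, so we hold $\hchi_{\sigma'}\otimes\hchi_{\sigma''}$ for a random such pair.

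If $\sigma$ is not cuspidal and its support has a small member, then $l>0$ has probability at least $1/(44nQ)$, by Lemma \ref{lem:large}. We try polynomially many copies, and after a success we continue with $\sigma'$ and $\sigma''$. There are fewer than $n$ successes in all. Except with exponentially small probability, each representation left at the end is small cuspidal or has no small member in its support. The first case occurs exactly when its rank is small.

\emph{Step 3: identification.} In the first case, test the vector against the at most $Q$ orthonormal candidates of Lemma \ref{lem:class}. In the second case, project onto the regular semisimple elements and apply $\Psi$. Then measure $\nu$, and measure in the basis of characters of $T_\nu$. On $\Phi_\sigma$ this last measurement would give the correct support with certainty, by (F3). So by \eqref{eq:Psi} we succeed with probability at least $|\langle\Phi_\sigma^{\mathrm{reg}},\Phi_\sigma\rangle|^2\geq(49/50)^2$. The labels of the $\rho_i$ are computed from $\vartheta$ by discrete logarithms. A majority vote finishes the proof.
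\end{proof}

\section{Fourier Transform: Finite Field Case}\label{sec:field}

\subsection{Cuspidal Case}

\begin{proposition}\label{prop:cusp}
The cuspidal representations $\rho$ of $G_d$, $d\leq n$, have efficient models on the spaces $\C^{Y_0}$, uniformly in $\rho$. In these models $\xi_\rho$ is a basis vector.
\end{proposition}
\begin{proof}
We first prepare $\hchi_\rho$. If $\rho$ is small, use Lemma \ref{lem:class}. Otherwise let $\vartheta$ belong to $\rho$. The vector $\Phi_\rho$ is supported on $k_d^{\times}$, and is the normalization of $(-1)^{d-1}\sum_{i<d}\vartheta^{q^i}$. It is efficient by (E2) and (E3). Truncate it, apply $\Psi^{-1}$, and project onto the label $\rho$ by Proposition \ref{prop:label}. The result is $\|\Phi^{\mathrm{reg}}_\rho\|^2\,\hchi_\rho$, which we normalize by Lemma \ref{lem:reg} and (E4).

Corollary \ref{cor:copy} now gives $f_{\xi,\xi}$. By cuspidality only $m=0$ occurs in Lemma \ref{lem:BZ}, so the vectors $g_y\xi$ form an orthonormal basis of $\rho$. By the same lemma $\ket y\mapsto f_{g_y\xi,\xi}$ is an efficient isometry. Transport right translation through it.
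\end{proof}

\subsection{Induced Representations}

Fix a support, and list it as $\rho_1,\dots,\rho_r$ with equal members adjacent. Let $m_\rho$ be the multiplicity of $\rho$. Let $P$ be the standard parabolic subgroup with blocks of sizes $d_{\rho_i}$, and let $N^-$ be the opposite unipotent radical. Put
$$\cI=\C[G]\otimes_{\C[P]}(\rho_1\otimes\dots\otimes\rho_r),\qquad\xi_0=\xi_{\rho_1}\otimes\dots\otimes\xi_{\rho_r}.$$
We represent $G/P$ by the elements $uw$, where $w$ is a permutation increasing on each block and $u\in U_w=U\cap wN^-w^{-1}$. By Gaussian elimination and Proposition \ref{prop:cusp}, $\cI$ is efficient.

For a word $a\in\{1,\dots,n\}^r$, let $c=c(a)$ be the composition with $c_j=\sum_{a_i=j}d_{\rho_i}$; zero parts are allowed. Let $w_a$ rearrange the blocks so that their letters increase, and so that blocks with equal letters appear in reverse order. Put
$$\xi_a=|U_{w_a}|^{-1/2}\sum_{u\in U_{w_a}}\psi_c(u)^{-1}\,uw_a\otimes\xi_0.$$
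Because of the reversal, $\psi_c$ is trivial on the part of $U\cap w_aPw_a^{-1}$ coming from the unipotent radical of $P$. On each block it is the standard generic character. Hence $\xi_a=|U_{w_a}|^{1/2}e_c(w_a\otimes\xi_0)$.

For fixed $c$ these vectors are supported on distinct Bruhat cells. By (F1) their number is $\dim e_c\cI$, so they form an orthonormal basis of $e_c\cI$. The map $\ket a\mapsto\ket c\otimes\xi_a$ is efficient, since $a$ can be computed from $c$ and the cell.

Suppose $\rho_i=\rho_{i+1}=\rho$, and put $d=d_\rho$. Let $\epsilon_\rho=\vartheta(-1)$ be the value of the central character at $-1$, and put $v_\rho=q^{-d/2}$. Let $s_i$ exchange the two blocks, and let $\varphi_i$ exchange the two tensor factors. Let $N_i\simeq\Mat_d(k)$ be the block root group in position $(i,i+1)$. We use the standard intertwining operators, cf.\ \cite[Chapter 1]{Hw85}:
$$S_i(g\otimes v)=\sum_{u\in N_i}gus_i\otimes\varphi_iv,\qquad R_i=-\epsilon_\rho q^{-d^2/2}S_i.$$

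\begin{lemma}\label{lem:R}
Multiply each $\xi_a$ by $\prod_\rho(-\epsilon_\rho)^{l_\rho}$, where $l_\rho$ is the number of inversions in the subword of $a$ belonging to $\rho$. Let $a'$ be $a$ with the letters in positions $i$ and $i+1$ exchanged. Then
\begin{equation}\label{eq:R}
R_i\xi_a=\begin{cases}\xi_{a'}&\text{if }a_i<a_{i+1},\\ v_\rho\xi_a&\text{if }a_i=a_{i+1},\\ \xi_{a'}+(v_\rho-v_\rho^{-1})\xi_a&\text{if }a_i>a_{i+1}.\end{cases}
\end{equation}
\end{lemma}
\begin{proof}
In $S_i^2$ the inner sum runs over $x\in\Mat_d(k)$. The term $x=0$ contributes $q^{d^2}$. The singular non-zero $x$ contribute nothing, by cuspidality. For invertible $x$ we use
$$\begin{pmatrix}1&0\\x&1\end{pmatrix}=\begin{pmatrix}1&x^{-1}\\0&1\end{pmatrix}s_i\begin{pmatrix}x&1\\0&-x^{-1}\end{pmatrix},\qquad\sum_{x\in G_d}\rho(x)\otimes\rho(-x^{-1})=\epsilon_\rho\frac{|G_d|}{\dim\rho}\,\varphi_i.$$
Since $|G_d|/\dim\rho=q^{d(d-1)/2}(q^d-1)$, we obtain $(R_i-v_\rho)(R_i+v_\rho^{-1})=0$.

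If $a_i<a_{i+1}$, then $w_{a'}=w_as_i$ and $|U_{w_{a'}}|=q^{d^2}|U_{w_a}|$. Moreover $w_aN_iw_a^{-1}$ lies in the kernel of $\psi_c$. Thus $S_i\xi_a=q^{d^2/2}\xi_{a'}$ before the change of signs. This is the first case, and the third follows from the quadratic relation.

On the representation of $G_{2d}$ induced from $\rho\otimes\rho$, the operator $R_i$ has trace zero. So its $v_\rho$-eigenspace is the larger of the two constituents, which is the generic one by (F2). If $a_i=a_{i+1}$, write $w_a=w's_i$. Then $w'$ moves the two blocks rigidly into one part of $c$. Hence $e_cw'=e_cw'e$, where $e$ is the Whittaker idempotent of this $G_{2d}$. As $R_i$ acts on $e(s_i\otimes\xi_0)$ by $v_\rho$, the second case follows.
\end{proof}

Thus $\bigoplus_ce_c\cI$ is identified with $\bigotimes_\rho(\C^n)^{\otimes m_\rho}$, and \eqref{eq:R} is Jimbo's action of the Hecke algebras \cite{Ji86}. We use Berg's theorem \cite{Br12} in the following form. For real $v>0$ there is a unitary map
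\begin{equation}\label{eq:berg}
(\C^n)^{\otimes m}\to\bigoplus_{\lambda\vdash m}\C^{\mathrm{SYT}(\lambda)}\otimes\C^{\mathrm{SSYT}(\lambda,n)}
\end{equation}
onto spaces indexed by standard and semistandard tableaux. It preserves contents. It makes the Hecke algebra act on the first factors, by pairwise inequivalent irreducible representations. It has circuits of size $\poly(m,n,\log(1/\varepsilon))$, uniformly in an efficiently computable $v$. (Depending on the convention, the deformation parameter is $v$ or $v^{-1}$; the theorem covers both.)

\begin{proposition}\label{prop:model}
Let $B_\lambda$ be the set of triples $(c,y,\mathsf S)$, where $c$ has positive parts, $y\in Y_c$, and $\mathsf S=(\mathsf S_\rho)$ consists of semistandard tableaux of shapes $\lambda_\rho$ with $\sum_\rho d_\rho\,\mathrm{content}(\mathsf S_\rho)=c$. Then $\pi_\lambda$ has an efficient model on $\C^{B_\lambda}$, uniformly in $\lambda$. In this model $\xi$ is a computable basis vector.
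\end{proposition}
\begin{proof}
By \eqref{eq:BZ} the algebra $\End_G(\cI)$ acts faithfully on $\bigoplus_ce_c\cI$. Its dimension is $\prod m_\rho!$ by (F1). Since $n\geq m_\rho$, the operators \eqref{eq:R} already generate an algebra of this dimension. Hence $\cI=\bigoplus_\lambda\C^{\mathrm{SYT}(\lambda)}\otimes V_\lambda$ with $V_\lambda$ irreducible, where $\lambda$ runs over the labels with the given support.

We check that $V_\lambda\simeq\pi_\lambda$. Let $\eta=(\eta_\rho)$ be another such label, and let $K_{\lambda\eta}=\prod K_{\lambda_\rho\eta_\rho}$ be the product of Kostka numbers. Impose $R_i=v_\rho$ whenever $i$ and $i+1$ lie in the same part of $\eta_\rho$. In the representation induced from a single part, this condition cuts out an irreducible subrepresentation. It contains the Whittaker vector $\xi_{(1,\dots,1)}$, so it is the generic constituent. By induction in stages and (F1), the subspace cut out in $\cI$ is $\sum_\lambda K_{\lambda\eta}\pi_\lambda$.

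On the other hand, the words of content $\eta$ span the Hecke module induced from this character. By \eqref{eq:berg} and Frobenius reciprocity, the same subspace is $\sum_\lambda K_{\lambda\eta}V_\lambda$. The Kostka matrix is invertible, and the claim follows.

Now fix the standard tableaux, say those filled row by row. Given $(c,y,\mathsf S)$, apply the inverses of the maps \eqref{eq:berg}, then $\ket a\mapsto\xi_a$ controlled by $c$, then \eqref{eq:BZ}. This is an efficient isometry from $\C^{B_\lambda}$ onto a copy of $\pi_\lambda$ in $\cI$. Transport the action through it. The vector $\xi$ corresponds to $(\mu,y^\circ,\mathsf S)$, where each column of length $l$ is filled with $t-l+1,\dots,t$.
\end{proof}

\subsection{General Case}

\begin{proof}[Proof of Theorem \ref{thm:field}]
Keep $\lambda$ in a control register, and let $V=\C^{B_\lambda}$. The complex conjugate representation $\overline V$ is also efficient. Let $\Theta'$ be the map of Corollary \ref{cor:copy} formed with $\overline\psi$ in place of $\psi$. Its distinguished vector in $\overline V$ is $\overline\xi$.

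For a unit vector $v$, the map $\overline w\mapsto f_{v,w}$ embeds $\overline V$ isometrically in $\C^G$ with left translation. Using $\Theta'$ on $\overline V$ and on $\C^G$ respectively, we have
$$\Theta'(\overline w)=\overline{f_{w,\xi}}\otimes\overline\xi,\qquad\Theta'(f_{v,w})=\overline{f_{w,\xi}}\otimes f_{v,\xi}.$$
Apply $\Theta$ to $v$ and $\Theta'$ to $\overline w$, and then invert the second of these two maps:
$$v\otimes\overline w\ \mapsto\ f_{v,\xi}\otimes\xi\otimes\overline{f_{w,\xi}}\otimes\overline\xi\ \mapsto\ f_{v,w}\otimes\xi\otimes\overline\xi.$$
The last two factors are basis vectors computable from $\lambda$, and we erase them. The vector $f_{v,w}$ is $\pi_\lambda$-isotypic under right translation, so we erase $\lambda$ by Proposition \ref{prop:label}. For $v=\ket j$ and $w=\ket i$ the output is $f^{\pi_\lambda}_{ij}$. This is the synthesis map. Theorem \ref{thm:field} is proved, and with it Theorem \ref{thm:main}.
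\end{proof}

\end{document}
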